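\documentclass[12pt,a4paper,oneside]{amsart}

\usepackage{amsfonts, amsmath, amssymb, amsthm, hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}

\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newtheorem{ques}[thm]{Question}

\numberwithin{equation}{section}

\renewcommand{\epsilon}{\varepsilon}
\renewcommand{\phi}{\varphi}

\begin{document}

\title[Cup products in small complexes]{Cup products in small complexes and neighbors in a coloring of the cube}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that in a simplicial complex with $N$ vertices all products of cohomology classes of degree at most $q$ vanish above dimension $C(q)\log^2 N$, and that this order of growth is the best possible. It follows that a triangulation of a closed aspherical or symplectic $d$-manifold, for example of a torus or a complex projective space, has at least $2^{c\sqrt d}$ vertices. It also follows that if no monochromatic component of a colored $d$-cube joins two opposite facets then some component touches at least $2^{c\sqrt d}-1$ others.
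\end{abstract}

\maketitle

\section{Introduction}

Cut the cube $Q^d=[0,1]^d$ into $n^d$ equal closed small cubes and color them. By Lebesgue's covering theorem, either a monochromatic connected component joins two opposite facets, or some $d+1$ components have a common point. Confirming a conjecture from~\cite{matpri2008}, Karasev~\cite{kar-cube} and Matdinov~\cite{matd2011} found how large, in terms of $n$, some component must be when the colors are few. We allow any number of colors and ask how the complexity of the coloring has to grow with $d$:

\begin{ques}
\label{neighbors-ques}
Suppose that no monochromatic component joins two opposite facets of $Q^d$. How many other components must one of the components touch?
\end{ques}

Lebesgue's theorem gives $d$ neighbors, while in the usual brick pattern a brick has $2^{d+1}-2$ of them. After passing to the nerve, the question becomes a local form of an old problem: how many vertices are needed to triangulate a given $d$-dimensional manifold?

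There the gap is of the same kind. The torus $T^d$ has a triangulation with $2^{d+1}-1$ vertices~\cite{kl1988}. The lower bounds known to us for tori, complex projective spaces, and general aspherical manifolds are quadratic in the dimension. They go back to Arnoux and Marin~\cite{am1991} and come from the cup-length or the Lusternik--Schnirelmann category, see~\cite{gmp2020}; in this way one shows that a complex with $N$ vertices has cup-length $O(\sqrt N)$. The estimates of~\cite{abbk2021} are stronger, but only for triangulations with a large edge-path systole. In the opposite direction, Adiprasito, Avvakumov, and Karasev~\cite{aak2022} triangulated $\mathbb RP^d$ with $2^{O(\sqrt d\log d)}$ vertices, and this was improved to $2^{O(\sqrt{d\log d})}$ in~\cite{fpp2022}.

Our main result replaces $\sqrt N$ with $\log^2 N$ for classes of bounded degree. It needs only a bound on the number of neighbors of a vertex, and it holds at the level of homotopy. All logarithms are binary.

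\begin{thm}
\label{main}
Let $q\ge 1$ and $N\ge 2$. Suppose that every vertex of a finite simplicial complex $X$ has fewer than $N$ neighbors. Let $P$ be a CW complex whose homotopy groups vanish in dimensions greater than $q$. Then every continuous map $X\to P$ is homotopic to a map into the skeleton of $P$ of dimension at most
$$
C(q)\log^2 N,
$$
where $C(q)$ depends only on $q$.

In particular, with any coefficient ring, a product of cohomology classes of $X$ of degrees between $1$ and $q$ vanishes if its total degree exceeds $C(q)\log^2 N$.
\end{thm}

The order $\log^2 N$ cannot be improved for any $q$, even if $N$ bounds the total number of vertices:

\begin{thm}
\label{sharp}
For every $m\ge 1$ there are simplicial complexes $X$ and $X'$, with at most $2^{32\sqrt m}$ vertices each, and classes $u\in H^2(X;\mathbb Z)$ and $w\in H^1(X';\mathbb Z/2)$ such that $u^m$ has infinite order and $w^m\neq 0$.
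\end{thm}

Thus the greatest length of a nonzero product of classes of positive degree at most $q$, over all complexes with $N$ vertices, is of order exactly $\log^2 N$. For manifolds and for Question~\ref{neighbors-ques} we obtain the following, with an absolute constant $c>0$.

\begin{cor}
\label{manifolds}
Let $M$ be a closed connected manifold of dimension $d\ge 1$ which is aspherical, or symplectic, or a real, complex, or quaternionic projective space. Then any finite simplicial complex homotopy equivalent to $M$ has a vertex with at least $2^{c\sqrt d}-1$ neighbors. In particular, a triangulation of $M$ has at least $2^{c\sqrt d}$ vertices.

Moreover, the fundamental group of an aspherical simplicial complex with $N\ge 2$ vertices has cohomological dimension at most $C(1)\log^2 N$.
\end{cor}

\begin{cor}
\label{cube}
Let $d\ge 2$ and let $Q^d$ be covered by finitely many closed sets, none of which meets two opposite facets. Then one of the sets meets at least $2^{c\sqrt d}-1$ others. This applies, in particular, to the components in Question~\ref{neighbors-ques}.
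\end{cor}

\begin{rem}
We recall a 2026 announcement by F.~Frick, K.~Hosseini, and their coauthors of the bound $2^{c\sqrt d}$ for the number of vertices of a triangulated $\mathbb RP^d$, together with polylogarithmic bounds for the $\mathbb Z/2$-index of complexes associated with sign matrices. We have not been able to check that text, and we claim no novelty for the vertex bound for $\mathbb RP^d$.
\end{rem}

\begin{rem}
The proof gives $C(q)=1152\,k^4(2k^k)^{2k}$ with $k=q+2$. We have not tried to make this constant small.
\end{rem}

\begin{rem}
The complexes in Theorem~\ref{sharp} are nerves of coverings of projective spaces; we do not claim that they are manifolds. They show that a bound better than $2^{c\sqrt m}$ for $\mathbb CP^m$ cannot follow from the nonvanishing of $u^m$ alone.
\end{rem}

The same method applies to an arbitrary finite metric space. Denote by $R(r)$ its Vietoris--Rips complex, whose faces are the subsets of diameter at most $r$.

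\begin{thm}
\label{rips}
Suppose that every closed ball of radius $r$ in a finite metric space contains at most $N$ points, $N\ge 2$. Then the inclusion $R(r)\subset R(2r)$ is homotopic to a map into the skeleton of dimension at most $10368\log^2 N$. So no homology class of higher dimension persists from $r$ to $2r$.
\end{thm}

\begin{rem}
The factor $2$ cannot be decreased. Take $m$ pairs of points, with distance $2$ inside each pair and all other distances equal to $1$. Then $R(r)$ is the same sphere $S^{m-1}$ for all $1\le r<2$.
\end{rem}

To prove Theorem~\ref{main} we view the points of $X$ as probability distributions on its vertices, and enlarge $X$ to the set of those distributions whose small samples are faces with high probability. Maps to $P$ extend to this set. On the other hand, it contains a sublevel set of a function whose Hessian has only $O(\log^2 N)$ negative directions, and this sublevel set contains $X$.

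Several ingredients are borrowed. Bounding the homotopy dimension through a Hessian is the method of Andreotti and Frankel~\cite{af1959}. The probability of sampling a face is the polynomial of Motzkin and Straus~\cite{ms1965}, in its hypergraph form. Playing an entropy term against the Hilbert--Schmidt norm of an interaction is familiar from the mean-field approximation, see~\cite{bm2017}. The choice of random vertices in Lemma~\ref{extension} is modeled on the random cones of~\cite{grom2010,kar2012}. The division into blocks in Section~\ref{sharp-sec} follows~\cite{aak2022}; the redundant coordinates and the small family of patterns used there are what removes the logarithmic factor.

Our results do not close the gap for the torus or for Question~\ref{neighbors-ques}, where the truth may well be exponential in $d$. We also leave open whether the cup-length of a complex with $N$ vertices is polylogarithmic in $N$ with no restriction on the degrees of the classes.

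\section{Almost faces of a complex}
\label{almost-sec}

Let $X$ and $N$ be as in Theorem~\ref{main}, and let $V$ be the vertex set of $X$. Put
$$
\Delta=\Big\{\lambda\in\mathbb R^V : \lambda_v\ge 0,\ \sum_v\lambda_v=1\Big\}.
$$
We identify $X$ with the set of those $\lambda\in\Delta$ whose support is a face. A sequence of vertices, possibly with repetitions, \emph{spans a face} if the set of its terms is a face of $X$. Fix an integer $k\ge 2$.

\begin{defn}
For $\lambda\in\Delta$ let $B(\lambda)$ be the probability that $k$ independent random vertices with distribution $\lambda$ do not span a face. For $\epsilon>0$ the set of \emph{almost faces} is
$$
U(k,\epsilon)=\{\lambda\in\Delta : B(\lambda)\le\epsilon\}.
$$
\end{defn}

The function $B$ vanishes on $X$, so $X\subset U(k,\epsilon)$. We also need its conditional versions. For a sequence $\omega$ of $j\le k$ vertices, let $B_\omega(\lambda)$ be the probability that $\omega$, followed by $k-j$ independent random vertices with distribution $\lambda$, does not span a face. These are polynomials in $\lambda$, the empty sequence gives $B$, and
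\begin{equation}
\label{average}
B_\omega(\lambda)=\sum_{v\in V}\lambda_v B_{\omega v}(\lambda)\quad\text{for } j<k.
\end{equation}
If $\omega$ itself does not span a face then $B_\omega\equiv 1$.

The function $B$ is far from convex. But adding a convex function with values in $[0,1]$ removes almost all of its negative directions:

\begin{lem}
\label{hessian}
Let $\beta>0$ and $\delta=1/(2\log N)$, and put
$$
\Phi(\lambda)=\beta B(\lambda)+\sum_{v\in V}\lambda_v^{1+\delta}.
$$
If the Hessian of $\Phi$ at a point of the relative interior of $\Delta$ is negative definite on a tangent subspace of dimension $\ell$ then
$$
\ell\le 8\beta^2k^4\log^2 N.
$$
\end{lem}

\begin{proof}
On $\Delta$ we have $B=1-F$, where
$$
F(\lambda)=\sum\lambda_{v_1}\cdots\lambda_{v_k},
$$
the sum being over all sequences $(v_1,\ldots,v_k)$ that span a face. At a point of $\Delta$ the second partial derivatives of this polynomial are
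$$
F_{vw}=k(k-1)\left(1-B_{vw}(\lambda)\right).
$$
Let $E$ be the set of ordered pairs $(v,w)$ that span a face, including the pairs $(v,v)$. Then $0\le F_{vw}\le k^2$, and $F_{vw}=0$ for $(v,w)\notin E$.

Write a tangent vector $\xi$ as $\xi_v=\lambda_v^{(1-\delta)/2}y_v$. The value of the Hessian of $\Phi$ on $\xi$ is
$$
\delta(1+\delta)\sum_v\lambda_v^{\delta-1}\xi_v^2-\beta\sum_{v,w}F_{vw}\xi_v\xi_w\ \ge\ \delta|y|^2-\beta\langle Ay,y\rangle,
$$
where $A$ is the symmetric matrix with entries $A_{vw}=F_{vw}(\lambda_v\lambda_w)^{(1-\delta)/2}$. Hence $\langle Ay,y\rangle>(\delta/\beta)|y|^2$ for all nonzero $y$ in a subspace of dimension $\ell$, and $A$ has at least $\ell$ eigenvalues greater than $\delta/\beta$. The sum of the squared eigenvalues equals the sum of the squared entries, so
\begin{equation}
\label{hs-norm}
\ell\,\frac{\delta^2}{\beta^2}\le\sum_{v,w}A_{vw}^2\le k^4\sum_{(v,w)\in E}(\lambda_v\lambda_w)^{1-\delta}.
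\end{equation}

Every vertex is the first term of at most $N$ pairs from $E$, and $E$ is symmetric. Therefore
$$
\sum_E\lambda_v\lambda_w\le 1\quad\text{and}\quad\sum_E\sqrt{\lambda_v\lambda_w}\le\sum_E\frac{\lambda_v+\lambda_w}{2}\le N.
$$
Since $0<2\delta\le 1$, H\"older's inequality gives
$$
\sum_E(\lambda_v\lambda_w)^{1-\delta}\le\Big(\sum_E\lambda_v\lambda_w\Big)^{1-2\delta}\Big(\sum_E\sqrt{\lambda_v\lambda_w}\Big)^{2\delta}\le N^{2\delta}=2.
$$
Together with (\ref{hs-norm}) this yields $\ell\le 2k^4\beta^2/\delta^2$, as required.
\end{proof}

We use the basic theorem of Morse theory in the following form~\cite[\S 3]{mil1963}. If a smooth function on a manifold without boundary has compact sublevel sets and only nondegenerate critical points, then its sublevel set at a regular value is homotopy equivalent to a finite CW complex, with one cell of dimension $j$ for each critical point of index $j$ in this set.

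\begin{lem}
\label{factor}
For any $k\ge 2$ and $\epsilon>0$ the inclusion $X\subset U(k,\epsilon)$ is homotopic to a map that factors through a finite CW complex of dimension at most
$$
72\,k^4\epsilon^{-2}\log^2 N.
$$
\end{lem}

\begin{proof}
Take $\Phi$ from Lemma~\ref{hessian} with $\beta=3/\epsilon$. Then
$$
\Phi\le 1\ \text{ on } X\quad\text{and}\quad\{\Phi\le 3\}\subset U(k,\epsilon).
$$
Let $o$ be the barycenter of $\Delta$ and let $h_t(\lambda)=(1-t)\lambda+to$. By compactness there is $s\in(0,1)$ such that $\Phi<2$ on $h_t(X)$ for all $t\in[0,s]$. So the inclusion of $X$ is homotopic in $U(k,\epsilon)$ to $h_s$, and $h_s(X)$ is a compact subset of the relative interior $\Delta^\circ$.

On $\Delta^\circ$ consider the smooth function
$$
\Psi(\lambda)=\Phi(\lambda)-\eta\sum_v\log\lambda_v+l(\lambda),
$$
where $\eta>0$ and $l$ is an affine function, nonnegative on $\Delta$. We take $\eta$ and $l$ so small that $\Psi<2$ on $h_s(X)$. By Sard's theorem, applied to the gradient of $\Psi-l$, we may also choose $l$ so that all critical points of $\Psi$ are nondegenerate.

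The function $\Psi$ tends to $+\infty$ at the boundary of $\Delta$, so its sublevel sets are compact. The difference $\Psi-\Phi$ is convex, so by Lemma~\ref{hessian} every critical point of $\Psi$ has index at most $8\beta^2k^4\log^2 N=72\,k^4\epsilon^{-2}\log^2 N$.

Choose a regular value $b\in(2,3)$ and put $W=\{\Psi\le b\}$. Since $\Psi\ge\Phi$, we have
$$
h_s(X)\subset W\subset U(k,\epsilon).
$$
It remains to replace $W$ with the homotopy equivalent CW complex given by Morse theory.
\end{proof}

Now we show that for small $\epsilon$ the enlargement keeps the low-dimensional topology of $X$. This step does not use $N$.

\begin{lem}
\label{extension}
Let $q\ge 1$, and put $k=q+2$, $L=2k^k$, and $\epsilon=L^{-k}/4$. Suppose that the homotopy groups of a space $P$ vanish in dimensions greater than $q$. Then every continuous map $f:X\to P$ is homotopic to a map that extends continuously to $U(k,\epsilon)$.
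\end{lem}

\begin{proof}
Take an iterated barycentric subdivision of $\Delta$ so fine that each of the finitely many functions $B_\omega$ varies by at most $\epsilon$ on each of its simplices. Let $K$ be the subcomplex formed by the simplices that meet $U(k,\epsilon)$ and their faces. Then $U(k,\epsilon)\subset K$, the subdivided $X$ is a subcomplex of $K$, and $B\le 2\epsilon$ on $K$. Denote by $\lambda^\tau$ the barycenter of a simplex $\tau$ of $K$.

To every simplex $\tau$ of $K$ of dimension at most $q+1$ we assign a vertex $v(\tau)\in V$ in the support of $\lambda^\tau$, so that for every chain $\tau_1\subsetneq\dots\subsetneq\tau_j$ of such simplices
\begin{equation}
\label{chain}
B_{v(\tau_1)\ldots v(\tau_j)}(\lambda^{\tau_j})\le 2\epsilon L^j.
\end{equation}
Note that here $j\le k$.

We proceed by induction on $\dim\tau$. Consider a chain $\tau_1\subsetneq\dots\subsetneq\tau_j=\tau$ and the sequence $\omega=v(\tau_1)\ldots v(\tau_{j-1})$, which is already defined. We claim that
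$$
B_\omega(\lambda^\tau)\le 3\epsilon L^{j-1}.
$$
For $j=1$ this holds because $B\le 2\epsilon$ on $K$. For $j>1$ it follows from (\ref{chain}) for the shorter chain, since $B_\omega$ varies by at most $\epsilon$ on $\tau$.

Choose $v(\tau)$ at random with distribution $\lambda^\tau$. By (\ref{average}) and Markov's inequality, (\ref{chain}) fails for the given chain with probability at most $3/(2L)$. The chains ending in $\tau$ correspond to ordered partitions of the vertex set of $\tau$, so there are at most $k^k=L/2$ of them. Hence with probability at least $1/4$ the inequality holds for all of these chains, and the induction step is done.

The right hand side of (\ref{chain}) is less than $1$, so the vertices $v(\tau_1),\ldots,v(\tau_j)$ span a face of $X$. To each simplex $\tau\subset X$ of dimension greater than $q+1$ we assign an arbitrary vertex $v(\tau)$ in the support of $\lambda^\tau$. If the last simplex of a chain lies in a face of $X$ then all the assigned vertices belong to that face. Therefore $\lambda^\tau\mapsto v(\tau)$ defines a simplicial map
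$$
g:X\cup K^{(q+1)}\to X
$$
on the barycentric subdivision, where $K^{(q+1)}$ is the $(q+1)$-skeleton. This map takes every face of $X$ into itself, so $g|_X$ is linearly homotopic to the identity.

The remaining simplices of $K$ have dimension at least $q+2$, and every map of a sphere of dimension at least $q+1$ to $P$ is null-homotopic. So $f\circ g$ extends over $K$, simplex by simplex. Its restriction to $X$ is homotopic to $f$.
\end{proof}

\section{Proof of Theorem~\ref{main} and of its applications}
\label{proof-sec}

\begin{proof}[Proof of Theorem~\ref{main}]
Take $k$ and $\epsilon$ from Lemma~\ref{extension} and put
$$
C(q)=72\,k^4\epsilon^{-2},\qquad D=\lfloor C(q)\log^2 N\rfloor.
$$
By Lemma~\ref{extension} a map $f:X\to P$ is homotopic to a composition $X\subset U(k,\epsilon)\to P$. By Lemma~\ref{factor} it is then homotopic to a composition $X\to Y\to P$, where $Y$ is a CW complex of dimension at most $D$. A cellular approximation of the second map has its image in the $D$-skeleton of $P$.

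Now let $x_i\in H^{q_i}(X;\Lambda)$, $i=1,\ldots,m$, where $\Lambda$ is a ring and $1\le q_i\le q$. These classes define a map $f$ from $X$ to a CW model $P$ of the product of the Eilenberg--MacLane spaces $K(\Lambda,q_i)$. The product $x_1\cdots x_m$ is the pullback under $f$ of a class of degree $q_1+\dots+q_m$. Since $f$ factors up to homotopy through a complex of dimension at most $D$, this pullback is zero when $q_1+\dots+q_m>D$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{manifolds}]
Let $X$ be homotopy equivalent to $M$, and let $N-1\ge 1$ be the greatest number of neighbors of a vertex of $X$.

If $M$ is a projective space then a power of a class of degree $1$, $2$, or $4$ is nonzero in $H^d(M;\mathbb Z/2)$. If $M$ is symplectic then a power of the class of the symplectic form is nonzero in $H^d(M;\mathbb R)$. In these cases Theorem~\ref{main} gives $d\le C(4)\log^2 N$.

If $X$ is any aspherical complex then the theorem applies with $q=1$ to the identity map of $X$. So the identity is homotopic to a map into the skeleton of dimension at most $C(1)\log^2 N$, and above this dimension the cohomology of $X$ vanishes for all local coefficient systems. This proves the last assertion of the corollary. For an aspherical $M$ it gives $d\le C(1)\log^2 N$, because $H^d(M;\mathbb Z/2)\neq 0$.
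\end{proof}

\begin{proof}[Proof of Corollary~\ref{cube}]
Replace the sets with their sufficiently small open neighborhoods. This changes neither the nerve nor the facets met by each set. Let $N-1$ be the greatest number of other sets met by one set; since the cube is connected, $N\ge 2$.

Put $m=\lfloor d/2\rfloor$ and consider the torus
$$
T=(\partial Q^2)^m\subset Q^d,
$$
with the last coordinate set to zero if $d$ is odd. Let $p_1,\ldots,p_m$ be its projections to the factors. Let $X$ be the nerve of the induced covering of $T$, and let $\phi:T\to X$ be the map given by a subordinate partition of unity. Every vertex of $X$ has fewer than $N$ neighbors.

View $\partial Q^2$ as a simplicial complex with four vertices. A set $G$ of the induced covering misses one facet from each opposite pair. So $p_j(G)$ misses two adjacent sides of the square, and therefore lies in the open star of some corner $s_j(G)$. If several sets contain a point $x\in T$ then their corners are vertices of the smallest simplex of $\partial Q^2$ containing $p_j(x)$. This shows that $s_j:X\to\partial Q^2$ is a simplicial map and that $s_j\circ\phi$ is linearly homotopic to $p_j$.

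Hence for $s=(s_1,\ldots,s_m):X\to T$ the composition $s\circ\phi$ is homotopic to the identity of $T$. The pullbacks under $s$ of the $m$ standard generators of $H^1(T;\mathbb Z)$ thus have a nonzero product. Theorem~\ref{main} gives $d/3\le m\le C(1)\log^2 N$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{rips}]
Apply Lemma~\ref{factor} to $X=R(r)$ with $k=2$ and $\epsilon=1/3$; then $72\,k^4\epsilon^{-2}=10368$. By cellular approximation it suffices to find a map $g:U(2,1/3)\to R(2r)$ whose restriction to $X$ is homotopic to the inclusion.

Let $b_v(\lambda)$ be the $\lambda$-measure of the closed ball of radius $r$ centered at $v$. On $U(2,1/3)$ we have
$$
\sum_v\lambda_v b_v(\lambda)=1-B(\lambda)\ge 2/3,
$$
so the numbers $\max\{b_v(\lambda)-1/2,\,0\}$ are not all zero. Dividing them by their sum we get a point $g(\lambda)\in\Delta$, depending continuously on $\lambda$. Two balls of measure greater than $1/2$ intersect, so $g(\lambda)\in R(2r)$.

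If $\lambda\in X$ then $b_v(\lambda)=1$ for every $v$ in the support of $\lambda$. The support of $g(\lambda)$ therefore contains that of $\lambda$, and the segment from $\lambda$ to $g(\lambda)$ lies in $R(2r)$. This gives the required homotopy.
\end{proof}

\section{Proof of Theorem~\ref{sharp}}
\label{sharp-sec}

Put $a=\lceil\sqrt{m+1}\,\rceil$, so that $m\le a^2-1$ and $2\le a\le 2\sqrt m$. We are going to cover $\mathbb CP^{a^2-1}$ with at most $2^{16a}$ sets so that the transition functions of the tautological line bundle have almost constant argument. The first Chern class will then come from the nerve.

View a vector $z\in\mathbb C^{a^2}$ as a sequence of $a$ polynomials $z_1,\ldots,z_a$ of degree less than $a$, and record it as the table of values
$$
z_{it}=z_i(t),\qquad 1\le i\le a,\quad 1\le t\le 2a.
$$
Let $\mu_i(z)$ be the $a$-th largest of the numbers $|z_{i1}|,\ldots,|z_{i,2a}|$. This is a continuous function of $z$. It is positive when $z_i\neq 0$, because a nonzero $z_i$ has fewer than $a$ roots.

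Call a position $(i,t)$ \emph{large} if $|z_{it}|\ge\mu_i(z)$, and call a row $i$ \emph{leading} if $\mu_i(z)=\max_j\mu_j(z)$. These are closed conditions, unchanged by scaling $z$. Every row has at least $a$ large positions, and
\begin{equation}
\label{nonzero}
\text{if $z\neq 0$ then $z_{it}\neq 0$ at every large position of a leading row.}
\end{equation}

We need a small supply of ways to pick a large position in each row:

\begin{lem}
\label{patterns}
There is a family $\Pi$ of at most $2a^2\,2^a$ maps $\pi:\{1,\ldots,a\}\to\{1,\ldots,2a\}$ with the following property. For any $a$-element subsets $L_1,\ldots,L_a$ of $\{1,\ldots,2a\}$ some $\pi\in\Pi$ satisfies $\pi(j)\in L_j$ for all $j$.
\end{lem}

\begin{proof}
For given subsets a uniformly random map is suitable with probability $2^{-a}$. So $2a^2\,2^a$ independent random maps are all unsuitable with probability at most $e^{-2a^2}$. There are at most $4^{a^2}<e^{2a^2}$ choices of the subsets.
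\end{proof}

We measure arguments of complex numbers in full turns, that is, in $\mathbb R/\mathbb Z$. A \emph{label} is a triple $\alpha=(i,\pi,\theta)$, where $i$ is a row, $\pi\in\Pi$, and $\theta$ is a function with values in $\frac1{16}\mathbb Z/\mathbb Z$ on the set of positions
$$
S_\alpha=\{(i,t):1\le t\le 2a\}\cup\{(j,\pi(j)):1\le j\le a\}.
$$
The number of labels is at most
$$
a\cdot 2a^2\,2^a\cdot 16^{3a}\le 2^{16a}\le 2^{32\sqrt m}.
$$

Let $G_\alpha\subset\mathbb CP^{a^2-1}$ consist of the points $[z]$ that satisfy two conditions:
\begin{itemize}
\item
The row $i$ is leading and all the positions $(j,\pi(j))$ are large. By (\ref{nonzero}) we may then denote by $s_\alpha$ the representative of $[z]$ that has the entry $1$ at the position $(i,\pi(i))$.
\item
At every position of $S_\alpha$ the entry of $s_\alpha$ is either zero or has its argument within $1/32$ of the corresponding value of $\theta$.
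\end{itemize}
The sets $G_\alpha$ are closed, and by Lemma~\ref{patterns} they cover the projective space. Each $s_\alpha$ is a nonvanishing section of the tautological line bundle on a neighborhood of $G_\alpha$. Define the transition functions by $s_\alpha=g_{\alpha\alpha'}s_{\alpha'}$.

Take two labels $\alpha=(i,\pi,\theta)$ and $\alpha'=(i',\pi',\theta')$. The position $(i',\pi(i'))$ belongs to both $S_\alpha$ and $S_{\alpha'}$. At a point of $G_\alpha\cap G_{\alpha'}$ this position is large because of $\alpha$, and its row is leading because of $\alpha'$. By (\ref{nonzero}) the entries of $s_\alpha$ and $s_{\alpha'}$ at this position are nonzero, and $g_{\alpha\alpha'}$ is their ratio. Hence on the whole of $G_\alpha\cap G_{\alpha'}$ the argument of $g_{\alpha\alpha'}$ stays within $1/16$ of a constant.

Replace the sets $G_\alpha$ with open neighborhoods $O_\alpha$, so small that the argument of every $g_{\alpha\alpha'}$ stays in an arc of length $1/4$ on $O_\alpha\cap O_{\alpha'}$. Then this argument has a continuous lift
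$$
\psi_{\alpha\alpha'}:O_\alpha\cap O_{\alpha'}\to\mathbb R
$$
with values in an interval of length $1/4$. Order the labels. For $\alpha<\alpha'<\alpha''$ the function
$$
\psi_{\alpha\alpha'}+\psi_{\alpha'\alpha''}-\psi_{\alpha\alpha''}
$$
on $O_\alpha\cap O_{\alpha'}\cap O_{\alpha''}$ takes integer values, and these functions form a \v Cech cocycle representing, up to sign, the first Chern class of the tautological bundle. The values of each of them lie in an interval of length $3/4$. So each is constant, even if the triple intersection is disconnected.

These constants form a simplicial $2$-cocycle on the nerve $X$ of the covering $\{O_\alpha\}$. Its class $u\in H^2(X;\mathbb Z)$ pulls back to a generator of $H^2(\mathbb CP^{a^2-1};\mathbb Z)$ under the canonical map to the nerve. Since $m\le a^2-1$, the class $u^m$ has infinite order.

To obtain $X'$, repeat the construction with real polynomials. The arguments now take only the values $0$ and $1/2$, so every transition function has a constant sign on its whole domain $O_\alpha\cap O_{\alpha'}$. These signs form a simplicial $1$-cocycle modulo $2$ on the nerve $X'$. Its class $w$ pulls back to the generator of $H^1(\mathbb RP^{a^2-1};\mathbb Z/2)$, and therefore $w^m\neq 0$. \qed

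\end{document}
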